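# Periodic Macdonald processes and the KPZ equation on an expanding circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the one-point distribution, at every finite time, of the KPZ equation on a circle whose length grows linearly from zero. The answer is a Gaussian average of Fredholm determinants. We also prove an exact duality: the expansion rates $a$ and $1/a$ give the same distribution after time and height are rescaled. In particular, the large-time fluctuations on a slowly expanding circle follow the finite-time distribution of the KPZ equation on the line. Both results come from identifying this equation as a scaling limit of periodic Macdonald processes of Hall–Littlewood type.

## 1. Introduction

Observables of Macdonald processes [BC14] have generating functions that are Fredholm determinants. These degenerate to the one-point distribution of the Kardar–Parisi–Zhang (KPZ) equation on the line [ACQ11, SS10]. Koshida [K20] introduced periodic Macdonald processes, which deform the periodic Schur processes of [B07], and computed their moments. He observed that periodicity puts an extra factor into the integrand, so that it is no longer a single determinant. He and Wheeler [HW23] later matched the Hall–Littlewood case with a six-vertex model on a cylinder. Extending [IMS21], they also found a symmetry between the deformation parameter and the periodicity parameter. It is natural to ask whether these processes solve a KPZ equation with periodic boundary conditions.

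On a circle of fixed length, exact distributions are known for TASEP and the periodic KPZ fixed point [P16, BL18, BLL26], and the periodic directed landscape was constructed in [ACS26]. For the KPZ equation itself, there are formulas for large-time cumulants [BD00] and bounds on fluctuations [DGK23]. To our knowledge, no finite-time distribution of a periodic KPZ equation has been found. We find it for a circle of length $aT$ at time $T$. This geometry models radial growth and has been studied numerically in [CTFO14]. The case of fixed length is not settled here.

Fix $a>0$ and put $\mathbb T=\mathbb R/\mathbb Z$. Let $W$ be white noise on $(0,\infty)\times\mathbb T$, and let $W^\circ$ be $W$ with its spatial mean removed. We consider the Itô equation

$$\partial_Tz=\frac1{2a^2T^2}\,\partial_y^2z+\frac{z\,\dot W^\circ}{\sqrt{aT}},\qquad z(0,\cdot)=1.\tag{1.1}$$

It has a unique solution, which is positive (Proposition 2.1). The function

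$$\mathcal Z(T,x)=(2\pi T)^{-1/2}e^{-x^2/2T}\,z(T,x/aT)$$

solves $\partial_T\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\cdot(\text{noise})$ with delta initial data, where the noise is white on $\mathbb R/aT\mathbb Z$ with its mean removed. See [BLR20] for changes of variables of this kind. The removed mean would only add to $\log\mathcal Z$ an independent Gaussian constant, whose variance $\int dS/(aS)$ diverges at time zero.

**Definition 1.1.** The centered height on the circle of expansion rate $a$ is
$$\mathcal H_a(T)=\log z(T,0)+T/24.$$
We write $\mathcal H_\infty(T)=\log(\sqrt{2\pi T}\,\mathcal Z(T,0))+T/24$ for its analogue with white noise on the line.

Our first theorem exchanges fast and slow expansion.

**Theorem 1.2.** *For all $a,T>0$,*
$$a\,\mathcal H_a(T)\overset{d}{=}\mathcal H_{1/a}(a^3T).$$

To describe the distribution itself, set

$$\sigma(k)=2\sinh\frac k2,\qquad w(k)=\frac{2}{k(1-e^{-k})(e^{ak}-1)}.$$

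Let $a>1$ and $0<\nu<1$, and let $B_1,B_2$ be independent Brownian motions. For $|\operatorname{Im}\xi|\le\frac12$ define

$$\begin{aligned}\Theta(\xi)=-\frac{T\xi^3}6&+\int_0^\infty\big(\sin k\xi-\sigma(k)\xi\big)\Big(\sqrt{w(k)}\,dB_1(k)+\nu\sigma(k)w(k)\,dk\Big)\\&+\int_0^\infty(\cos k\xi-1)\sqrt{w(k)}\,dB_2(k).\end{aligned}$$

This phase gives a random deformation of the Airy function, and a kernel on $L^2(0,\infty)$:

$$A(x)=\int_{\mathbb R-i/2}e^{i\Theta(\xi)-ix\xi}\,\frac{d\xi}{2\pi},\qquad K_s(x,x')=\int_{\mathbb R}\frac{A(x+v)\overline{A(x'+v)}}{1+e^{s-v}}\,dv.$$

**Theorem 1.3.** *For $a>1$, $T>0$ and $0<\nu<1$,*

$$\mathbb E\,e^{\nu\mathcal H_a(T)}=\frac{(2\pi T)^{\nu/2}(aT)^{\nu(1-\nu)/2a}}{c_a(\nu)}\int_{\mathbb R}e^{\nu s}\,\mathbb E\big[1-\det(1-K_s)\big]\,ds,$$

*where*

$$c_a(\nu)=\frac{\Gamma(1-\nu)}\nu\exp\int_0^\infty\Big[\frac{w(k)}2\Big(e^{\nu k}-1-\nu(1-e^{-k})-\nu^2\sigma(k)^2\Big)-\frac{\nu(1-\nu)e^{-k}}{2ak}\Big]dk.$$

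A Laplace transform on an interval determines a law. Theorem 1.3 therefore gives the law for $a>1$, Theorem 1.2 gives it for $a<1$, and $a=1$ follows by continuity (Remark 2.3). At $a=\infty$ we have $w=0$, and $K_s$ becomes the kernel of [ACQ11, SS10].

Integer moments can also be computed at several points.

**Theorem 1.4.** *Let $n<a$ and $y_1\le\dots\le y_n\le y_1+1$. Put $f(\zeta)=\frac1\pi\sin\frac{\pi\zeta}a\,\Gamma\big(\frac{\zeta-1}a\big)\Gamma\big(1-\frac{\zeta+1}a\big)$. Then*

$$\mathbb E\prod_{j=1}^nz(T,y_j)=\frac{(2\pi T)^{n/2}}{(a^2T)^{n(n-1)/2a}}\prod_{j=1}^n\frac{\Gamma(1-1/a)}{\Gamma(1-j/a)}\int\prod_{i<j}f(\zeta_i-\zeta_j)\prod_{j=1}^ne^{T(\zeta_j+ay_j)^2/2}\frac{d\zeta_j}{2\pi i},$$

*where $\zeta_j$ runs upward along $\operatorname{Re}\zeta_j=-ja/n$.*

The duality has two immediate consequences.

**Corollary 1.5.** *(i) For all real $a>0$, we have $\mathbb E\,z(T,0)^a=e^{(a^3-a)T/24}$.*

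*(ii) For fixed $\tau>0$, the variable $a\,\mathcal H_a(\tau/a^3)$ converges in law to $\mathcal H_\infty(\tau)$ as $a\to0$.*

In (ii), the time $T$ and the length $L=aT$ tend to infinity with $L^3/T^2=\tau$. This is the relaxation scale of [BL18]. The corresponding zero-temperature asymptotics come from periodic Schur processes; see [BB19, IMS21, DSYZ26].

The sections are arranged in the following way. Sect. 2 collects facts on symmetric functions and constructs $z$. Sect. 3 realizes periodic Hall–Littlewood measures by a growth model on a cone. Its two statements are Plancherel versions of results of [HW23], for which we include proofs. Sect. 4 proves the scaling limit and Theorem 1.2. In Sect. 5 we turn Koshida's extra factor into a Gaussian average and prove Theorem 1.3. Sect. 6 proves Theorem 1.4.

## 2. Preliminaries

### 2.1. Periodic Hall–Littlewood measures

We use the notation of [M95], with $P,Q$ the Hall–Littlewood functions of parameter $t$, and $(x;t,u)_\infty=\prod_{i,j\ge0}(1-xt^iu^j)$. Let $0<t,u<1$. The periodic Macdonald measure of [K20] with $q=0$ and both specializations equal to $\rho$ is

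$$\mathbb P(\lambda)=\frac1\Pi\sum_\mu u^{|\mu|}P_{\lambda/\mu}(\rho)Q_{\lambda/\mu}(\rho),\qquad \Pi=\frac1{(u;u)_\infty}\exp\sum_{n>0}\frac{1-t^n}{1-u^n}\frac{p_n(\rho)^2}n.\tag{2.1}$$

Write $\ell=\ell(\lambda)$. Let $\chi_u$ have the law of $\ell$ when $\rho=0$, so that $\mathbb P(\chi_u\le n)=(u;u)_\infty/(u;u)_n$.

We need two known identities. The first is Koshida's moment formula [K20, Corollary 1.4 and Subsect. 5.5]. As formal series, with CT denoting the constant term,

$$\mathbb E\,t^{-n\ell}=\frac{(u;u)_\infty^n}{(u/t;u)_\infty^n}\,\mathrm{CT}\prod_{i<j}\frac{(v_j/v_i;u)_\infty(uv_i/v_j;u)_\infty}{(t^{-1}v_j/v_i;u)_\infty(t^{-1}uv_i/v_j;u)_\infty}\prod_{i=1}^nF(v_i),\tag{2.2}$$

where

$$F(v)=\exp\sum_{m>0}(-1)^{m-1}\frac{t^{-m/2}-t^{m/2}}{1-u^m}\,\frac{p_m(\rho)}m\,(v^m+v^{-m}).$$

The second is Borodin's identity [B18], which expresses the $q$-independence of [K20, Corollary 1.4] at $u=0$. Let $\gamma$ be a complex specialization with $p_n(\gamma)$ decaying exponentially. For the probability measures proportional to $P_\lambda(\gamma)Q_\lambda(\bar\gamma)$ and to $|s_\lambda(\gamma)|^2$, and for $\zeta>0$,

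$$\mathbb E_{\rm HL}\frac1{(-\zeta t^{1-\ell};t)_\infty}=\mathbb E_{\rm Schur}\prod_{j\ge1}\frac1{1+\zeta t^{j-\lambda'_j}}.\tag{2.3}$$

This is an identity of formal series in the two specializations. It holds for such $\gamma$ because both observables are bounded and both Cauchy sums converge.

### 2.2. The stochastic heat equation

Let $\|\cdot\|$ be the norm of $L^2(\mathbb T)$ and $\bar g$ the mean of $g$. Thus $\int g\,dW^\circ=\int(g-\bar g)\,dW$. Let $G_{S,T}$ be the heat kernel on $\mathbb T$ of variance $(1/S-1/T)/a^2$. Equation (1.1) means

$$z(T,y)=1+\int_0^T\!\!\int_{\mathbb T}G_{S,T}(y-y')\,z(S,y')\,\frac{W^\circ(dS\,dy')}{\sqrt{aS}}.\tag{2.4}$$

For $T_0>0$ and a probability measure $\mathfrak m$, let $z^{\mathfrak m,T_0}$ be the solution started from $\mathfrak m$ at time $T_0$. We write $z^{T_0}$ when $\mathfrak m$ is uniform. By Itô's product rule, the solution driven by $W$ instead of $W^\circ$ is $\mathcal E\,z^{\mathfrak m,T_0}$. Here $\mathcal E$ is the stochastic exponential of the mean of the noise. It is independent of $W^\circ$, and

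$$\mathbb E\,\mathcal E(T)^\nu=(T/T_0)^{\nu(\nu-1)/2a}.\tag{2.5}$$

From a positive starting time, existence, uniqueness and positivity are standard [BC95, Mu91].

**Proposition 2.1.** *Equation (2.4) has a unique predictable solution with $\mathbb E\|z(T)\|^2$ bounded on bounded intervals. It is positive, has all moments, and tends to $1$ in $L^2$ as $T\to0$. Moreover, $\mathcal H_a(T)\to\mathcal H_\infty(T)$ in law as $a\to\infty$.*

*Proof.* Fourier expansion gives $\|G_{S,T}-1\|^2\le a\sqrt{ST/(T-S)}$. Define

$$\mathcal Ig(T)=\int_0^T\sqrt{\frac T{S(T-S)}}\,g(S)\,dS,\qquad \mathcal Jg(T)=\int_0^T\frac{g(S)}{aS}\,dS.$$

The kernel of $\mathcal I$ is at most $S^{-1/2}+(T-S)^{-1/2}$, and $\mathcal I1=\pi\sqrt T$. Hence $\mathcal I$ and $a\mathcal J\mathcal I$ have operator norms $O(b^{-1/2})$ for the norm $\sup_Te^{-bT}|g(T)|$.

Let $z_0=1,z_1,z_2,\dots$ be the Wiener chaos terms obtained by iterating (2.4). Put $\alpha_k=\mathbb E\|z_k\|^2$ and $\beta_k=\mathbb E\|z_k-\bar z_k\|^2$. Itô's isometry gives

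$$\beta_0=0,\qquad\beta_{k+1}\le\mathcal I\alpha_k,\qquad\alpha_{k+1}=\beta_{k+1}+\mathcal J\beta_k.\tag{2.6}$$

Taking $b$ large, we see that $\alpha_k$ decays faster than any exponential, uniformly for bounded $T$ and $1/a$. By rotation invariance $\alpha_k=\mathbb Ez_k(T,y)^2$. Hypercontractivity then shows that $z=\sum z_k$ converges in every $L^n$.

The same inequalities give uniqueness and $\mathbb E\|z-1\|^2=O(\sqrt T)$. The conditional expectation of $z$ given the noise after $T_0$ is $z^{T_0}$. Therefore

$$z^{T_0}(T,y)\to z(T,y)\quad\text{in every }L^n\text{ as }T_0\to0,\tag{2.7}$$

and $z\ge0$. Strict positivity follows by restarting at $T_0$, since $z(T_0)\ne0$ with probability tending to one.

For the limit $a\to\infty$, use $x=aTy$ and restrict one white noise on the half-plane to $|x|<aT/2$. The kernel in (2.4) becomes the $aS$-periodization of the Gaussian density with mean $xS/T$ and variance $S(T-S)/T$. This density is the kernel in the chaos expansion of $\mathcal Z/\mathbb E\mathcal Z$ on the line.

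By (2.6), times $S<\varepsilon$ contribute $O(\sqrt\varepsilon)$ to the variance of each $z_k$, uniformly in $a\ge1$. On $[\varepsilon,T]$, the mean of the noise contributes $O(a^{-1}\log(T/\varepsilon))$, and the kernels converge in $L^2$. Induction on $k$ shows that every $z_k$ converges in $L^2$ to its counterpart on the line. The uniform decay of $\alpha_k$ finishes the proof. ∎

**Lemma 2.2.** *For fixed $T$, we have $\sup_{\mathfrak m}\mathbb E\|z^{\mathfrak m,T_0}(T)-z(T)\|^2\to0$ as $T_0\to0$.*

*Proof.* The initial term of $z^{\mathfrak m,T_0}-z^{T_0}$ has mean zero. Its squared norm is at most $g(T)=a\sqrt{T_0T/(T-T_0)}\,\mathbf 1_{T>T_0}$. As in (2.6), the function $\alpha=\mathbb E\|z^{\mathfrak m,T_0}-z^{T_0}\|^2$ satisfies

$$\alpha\le g+\mathcal Jg+(\mathcal I+\mathcal J\mathcal I)\alpha.$$

For $T>T_0$ we have $\mathcal Ig=a\pi\sqrt{T_0T}$ and $\mathcal Jg\le\sqrt{T_0}\log(4T/T_0)$. Iteration gives $\alpha(T)\le g(T)+o(1)$. Now use (2.7). ∎

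## 3. Polynuclear growth on a cone

We place the $t$-deformed polynuclear growth model of [ABW23] on the quadrant $X,Y>0$, modulo $(X,Y)\sim(uX,Y/u)$. Write $X=\frac r2e^\omega$ and $Y=\frac r2e^{-\omega}$. Then $r$ is time, and $\omega$ lives on a circle of length $|\log u|$.

Put $\kappa=t^{-1}-1$. Nucleations form a Poisson process of intensity $dX\,dY/\kappa$. Each emits one ray in the $X$ direction and one in the $Y$ direction. Two rays that meet cross with probability $t$ and annihilate otherwise.

The height $h$ is zero before the first nucleation and rises by one across each ray as $X$ or $Y$ increases. Each region $r\le R$ has finite area, so it contains finitely many events. We write $H_{t,u}(\eta)$ for the height at a point with $r=2\eta(t^{-1/2}-t^{1/2})$. Its law does not depend on $\omega$.

**Proposition 3.1.** *Let $\rho$ be the Plancherel specialization $p_n(\rho)=(1-u)\eta\,\delta_{n,1}$. Under (2.1), $\ell\overset d=H_{t,u}(\eta)+\chi_u$ with independent summands.*

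*Proof.* We use randomized growth diagrams, in the manner of [SaSt90, BM18]. If $\lambda/\mu$ is a box in column $i$, put

$$\psi_{\lambda/\mu}=1-t^{m_{i-1}(\mu)},\qquad\varphi_{\lambda/\mu}=\frac{1-t^{m_i(\lambda)}}{1-t},\qquad m_0=\infty.$$

These are the Pieri coefficients [M95, III.5], the second divided by $1-t$. The lowest order of the skew Cauchy identity gives

$$\psi_{\mu/\pi}\varphi_{\tilde\mu/\pi}=\varphi_{\lambda/\mu}\psi_{\lambda/\tilde\mu},\qquad 1+\sum_{\pi\nearrow\mu}(\psi\varphi)_{\mu/\pi}=\sum_{\mu\nearrow\lambda}(\psi\varphi)_{\lambda/\mu}.\tag{3.1}$$

In the first identity, $\mu\ne\tilde\mu$ both cover $\pi$, and $\lambda=\mu\cup\tilde\mu$. Let $\mu^\pm$ be $\mu$ with a box added to or removed from the first column. Giving weight zero to an impossible removal, we also have

$$1+t(\psi\varphi)_{\mu/\mu^-}=(\psi\varphi)_{\mu^+/\mu}.\tag{3.2}$$

Now let all rays continue, and label the regions by partitions that gain one box across each ray. The label of a new region is chosen by the following rules.

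- A nucleation in $\mu$ produces $\mu^+$.
- A meeting with side regions $\mu\ne\tilde\mu$ produces $\mu\cup\tilde\mu$.
- Suppose both side regions are $\mu$. If the rays carry a first-column box, the meeting produces $\mu^+$ with probability $t$. In all remaining cases it produces $\lambda\ne\mu^+$ with probability proportional to $(\psi\varphi)_{\lambda/\mu}$.

The first-column rays follow the original growth model. By (3.1) and (3.2), the rules preserve the weights given by $\psi$ on horizontal steps, $\varphi$ on vertical steps and $1$ on nucleations.

Let $(X,Y)$ be the observation point. On the cone, the rectangle $(u^{i+1}X,u^iX]\times(u^{j+1}Y,u^jY]$ depends only on $k=i+j$. Call it $R_k$ and rescale it to the unit square. It contains on average $cu^k$ nucleations, where $c=(1-t)p_1(\rho)^2$. Its incoming rays are the outgoing rays of $R_{k+1}$.

Outgoing data consist of partitions $\mu\subset\lambda$, two saturated chains between them, and two increasing lists of ray positions. Let $\mathsf P_k$ be the law with density proportional to

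$$u^{|\mu|}(cu^k)^{|\lambda/\mu|}\prod\psi\prod\varphi.$$

The incoming law $\mathsf P_{k+1}$ has the factor $u^{|\pi|}(cu^{k+1})^{|\mu/\pi|}=u^{|\mu|}(cu^k)^{|\mu/\pi|}$. Each nucleation supplies another factor $cu^k$. Fix the outgoing positions and sweep through the cells of the resulting grid. Weight preservation shows that $R_k$ maps $\mathsf P_{k+1}$ to $\mathsf P_k$.

Under $\mathsf P_0$, the partition $\lambda$ has law (2.1). As $k\to\infty$, $\mathsf P_k$ converges in total variation to the law with no rays and one partition of weight proportional to $u^{|\mu|}$. The probability of a nucleation in $\bigcup_{j\ge k}R_j$ also tends to zero. The claim follows. ∎

**Proposition 3.2** ([HW23]). *We have $H_{t,u}(\eta)\overset d=H_{u,t}(\eta)$.*

*Proof.* In $n$ variables, use the torus scalar product with weight $\frac1{n!}\prod_{i\ne j}\frac{1-v_i/v_j}{1-tv_i/v_j}$. It satisfies $\langle P_\lambda,Q_\mu\rangle=\delta_{\lambda\mu}(1-t)^n/(t;t)_{n-\ell(\lambda)}$ for $\ell(\lambda)\le n$ [M95, VI.9]. Put $E=\exp\big((1-t)(1-u)\eta\sum v_i\big)$. The Pieri rules give

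$$\mathbb P(\ell+\chi_t\le n)=\frac{(t;t)_\infty}{\Pi\,(1-t)^n}\sum_\mu u^{|\mu|}\langle EP_\mu,EQ_\mu\rangle.$$

By the Cauchy identity, this equals

$$\frac{(t;t)_\infty(u;u)_\infty(1-tu)^n}{e^{(1-t)(1-u)\eta^2}\,n!\,(1-t)^n(1-u)^n}\int|E|^2\prod_{i\ne j}\frac{(1-v_i/v_j)(1-tuv_i/v_j)}{(1-tv_i/v_j)(1-uv_i/v_j)},$$

with Haar measure on the torus. So the law of $H_{t,u}(\eta)+\chi_u+\chi_t$ is symmetric in $t$ and $u$. Divide its generating function by those of $\chi_u$ and $\chi_t$. ∎

## 4. Scaling limit and duality

From now on, $t=e^{-\delta}$ and $u=e^{-a\delta}$. The macroscopic coordinates are $T=\delta^2r$ and $y=\omega/(a\delta)\in\mathbb T$. The growth near the apex contributes a divergent random height. We will cancel it by proving convergence uniformly in the state at a small positive time.

### 4.1. Hopf–Cole transform

Put $Z=t^{-h}$, and let $Z_-$ be its value just before an event. The measure $\partial_X\partial_YZ$ has atoms $\kappa Z_-$, $-\kappa Z_-$ and $\kappa^2Z_-$ at nucleations, annihilations and crossings, respectively. Since $t\kappa=1-t$,

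$$M=\partial_X\partial_YZ-Z\,dX\,dY$$

is an orthogonal martingale measure in the time $r$. This is the analogue of the telegraph equation of [BG19].

The atoms of $\partial_X\partial_Y(Z^2)$ are obtained by replacing $\kappa$ with $\kappa(\kappa+2)$ and $Z_-$ with $Z_-^2$. Let $M^{\rm c}$ be the part of $M$ carried by meetings of rays. Checking the three kinds of events gives a pathwise formula for the quadratic variation:

$$[M]=\frac\kappa{\kappa+2}\,\partial_X\partial_Y(Z^2)-2\kappa Z_-M^{\rm c}.\tag{4.1}$$

Fix the configuration at time $r_0=T_0/\delta^2$. On a bounded time interval, the increase of $h$ is at most a constant times the number of rays. All quantities below therefore have finite moments for fixed $\delta$.

The measure $\frac{r_0}2(\partial_rZ+Z)(r_0,\omega)\,d\omega$ is positive. Let $m$ be its mass and $\mathfrak m_\delta$ its normalization on $\mathbb T$. With $s=r-r_0$, set

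$$z^\delta(T,y)=\frac{a\sqrt{T_0T}}{\delta m}\,e^{-s}Z,\qquad N=\sqrt{\frac{T_0}T}\,\frac{e^{-s}}m\,M.$$

### 4.2. Convergence from arbitrary data

**Proposition 4.1.** *Take any sequence of initial configurations with $\delta\to0$ and $\mathfrak m_\delta\to\mathfrak m$ weakly. If $T_\delta\to T>T_0$, then $z^\delta(T_\delta)$ converges in law in $L^2(\mathbb T)$ to $\mathcal E(T)z^{\mathfrak m,T_0}(T)$. Its second moment stays bounded.*

*Proof.* We use a martingale problem, as in [BG97]. We work on a fixed interval $[T_0,T_1]$ with $T_1>T$. Constants do not depend on $\delta$ or on the initial configuration.

*Step 1: kernels.* For two points of the quadrant, put

$$\Delta=r-r',\qquad b=\omega-\omega',\qquad d^2=\Delta^2-4rr'\sinh^2(b/2).$$

The Riemann function of $\partial_X\partial_Y-1$ is the Bessel function $I_0(d)$ on $|b|\le\log(r/r')$. Riemann's formula gives $Z=Z_0+\int_{r'>r_0}I_0(d)\,dM$ on the quadrant, where

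$$\begin{aligned}Z_0(r,\omega)={}&\frac12\sum_\pm Z\big(r_0,\omega\pm\log\tfrac r{r_0}\big)\\&+\frac{r_0}2\int\Big[I_0(d)\,\partial_rZ+(r\cosh b-r_0)\frac{I_1(d)}d\,Z\Big](r_0,\omega')\,d\omega'.\end{aligned}$$

We have $\Delta-d\ge rr'b^2/2\Delta$ and $r\cosh b-r'\le C\Delta$. We also use $I_0(d)\le Ce^d(1+d)^{-1/2}$ and $I_1(d)/d\le Ce^d(1+d)^{-3/2}$. Both kernels in $Z_0$ are thus at most

$$Ce^\Delta(1+\Delta)^{-1/2}e^{-rr'b^2/4\Delta}.$$

Since $|\partial_\omega Z|=r\partial_rZ$, we have $\sup Z(r_0,\cdot)\le Cm$. Also $\int Z(r_0,y)\,dy\le C\delta m$, so $\|Z(r_0)\|^2\le C\delta m^2$.

Let $G^\delta_{S,T}$ be the periodization of $a\sqrt{ST}\,\delta^{-1}e^{-\Delta}I_0(d)$, where $S=\delta^2r'$. Let $z_0^\delta$ be $Z_0$ rescaled like $Z$. Then

$$z^\delta(T,y)=z_0^\delta(T,y)+\int G^\delta_{S,T}(y-y')\,N(dS\,dy').\tag{4.2}$$

The bounds above, together with the support condition when $\Delta\le1$, give

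$$\|G^\delta_{S,T}\|^2\le C\delta^{-1}\Delta(1+\Delta)^{-3/2},\qquad\|z_0^\delta(T)\|^2\le C\delta^{-1}(1+s)^{-1/2}.\tag{4.3}$$

Since $I_0(d)\sim I_1(d)\sim e^d/\sqrt{2\pi d}$, we also get $G^\delta_{S,T}\to G_{S,T}$ and $z_0^\delta(T)\to G_{T_0,T}*\mathfrak m$. Both limits are uniform when the two times are separated.

*Step 2: second moments.* Put

$$V(s)=m^{-2}\,\mathbb E\|Z(r_0+s)\|^2,\qquad U(s)=m^{-2}\,\mathbb E[M](r_0<r\le r_0+s).$$

In our coordinates, $dX\,dY=\frac r2\,dr\,d\omega$ and $\partial_X\partial_Y=\partial_r^2+r^{-1}\partial_r-r^{-2}\partial_\omega^2$. Integrate (4.1) over the strip and drop the nonpositive boundary term at $r_0$. This gives $U\le CV'$.

Let $g(s)=s(1+s)^{-3/2}e^{2s}$. By (4.2) and (4.3),

$$V(s)\le C\delta e^{2s}(1+s)^{-1/2}+C\delta\int_0^sg(s-s')\,dU(s').$$

Since $g(0)=0$ and $g'\ge0$, two integrations by parts bound the last integral by

$$CV(s)+C\int_0^se^{2(s-s')}(1+s-s')^{-1/2}V(s')\,ds'.$$

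Absorb the term $C\delta V(s)$ and apply the singular Gronwall lemma on $s\le C\delta^{-2}$. We obtain $V(s)\le C\delta e^{2s}(1+s)^{-1/2}$. As $U$ is increasing, we also have $U(s+1)\le CV(s+2)$. Hence

$$\mathbb E\|z^\delta(T)\|^2+\delta^{-2}\,\mathbb E[N]\big([T,T+\delta^2]\times\mathbb T\big)\le C(T-T_0+\delta^2)^{-1/2}.\tag{4.4}$$

Let $Z^*=\sup e^{-s}Z/m$. The future of a point with $s\in[j,j+1]$ contains, at $s=j+2$, an arc of $y$-length at least $c\delta$. By monotonicity of $Z$,

$$\mathbb E(Z^*)^2\le C\delta^{-1}\sum_{j\le C\delta^{-2}}e^{-2j}V(j+2)\le C/\delta.\tag{4.5}$$

The largest jump of $N$ is at most $\kappa Z^*$, so it tends to zero in $L^2$.

*Step 3: finitely many modes.* Let $G^J$ be the Fourier truncation of $G$ to frequencies $|j|\le J$, and set

$$z^{\delta,J}(T)=G^J_{T_0,T}*\mathfrak m+\int G^J_{S,T}\,dN.$$

By Step 1, (4.4) and Itô's isometry,

$$\limsup_{\delta\to0}\mathbb E\|z^\delta(T)-z^{\delta,J}(T)\|^2\le\|(G-G^J)_{T_0,T}\|^2+C\int_{T_0}^T\frac{\|(G-G^J)_{S,T}\|^2}{\sqrt{S-T_0}}\,dS.\tag{4.6}$$

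The right side tends to zero as $J\to\infty$. The same conclusion holds along $T_\delta\to T$, and, by dominated convergence, after integration over $T$.

*Step 4: quadratic variation.* Let $\phi$ be smooth with compact support in $(T_0,T_1)\times\mathbb T$. Test (4.1) against $\phi\,(T_0/T)e^{-2s}m^{-2}$. Applying $\partial_X\partial_Y$ to this function replaces $\phi$ by $4\phi+O(\delta^2)$. Moreover, $dX\,dY=aT\,dT\,dy/(2\delta^3)$.

By Davis' inequality, (4.4) and (4.5), the martingale term has $L^1$ norm at most

$$C\kappa\,\mathbb E\big(Z^*[N]^{1/2}\big)=O(\sqrt\delta).$$

Consequently,

$$\int\phi\,d[N]-\iint\phi\,(z^\delta)^2\,\frac{dT\,dy}{aT}\longrightarrow0\quad\text{in }L^1.\tag{4.7}$$

By (4.4), this extends to a smooth function of $y$ times the indicator of a time interval.

*Step 5: identification.* For fixed $J$, Doob's inequality shows that $\sup_T\|z^{\delta,J}(T)\|$ is tight. Together with (4.6) and (4.7), this shows that the increasing processes $[N]([T_0,\cdot]\times\mathbb T)$ are tight with continuous limits. By Lenglart's inequality, Aldous' criterion and the bound on jumps, so are the Fourier coefficients of $N$.

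Along a subsequence, these coefficients converge jointly to continuous martingales. Their brackets converge with them, since the largest jumps are bounded in $L^1$ [JS03, Sect. VI.6]. Each $z^{\delta,J}$ is a continuous functional of finitely many coefficients. By (4.6), $z^\delta$ converges jointly with them to a predictable field $\hat z$, both in space-time $L^2$ and at time $T_\delta$.

By (4.7), the limit $\hat N$ is a continuous orthogonal martingale measure of intensity $\hat z^2\,dT\,dy/(aT)$. On an extended probability space it equals $\hat z\,W/\sqrt{aT}$ for a white noise $W$ [EM90]. Finally, $\hat z=G*\mathfrak m+\int G\,d\hat N$. Uniqueness of mild solutions identifies $\hat z$. ∎

### 4.3. Proof of Theorem 1.2

With $\eta=T/(2\delta^3)$, put

$$\Psi^a_\delta(\nu,T)=\mathbb E\,e^{\nu\delta(H_{t,u}(\eta)-2\eta)},\qquad e_a(\nu)=\frac{\nu(\nu-1-a)}{2a}.$$

**Proposition 4.2.** *For $0<\nu\le1$ and $T,\tilde T>0$,*

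$$\lim_{\delta\to0}\frac{\Psi^a_\delta(\nu,T)}{\Psi^a_\delta(\nu,\tilde T)}=\Big(\frac T{\tilde T}\Big)^{e_a(\nu)}\frac{\mathbb E\,e^{\nu\mathcal H_a(T)}}{\mathbb E\,e^{\nu\mathcal H_a(\tilde T)}}.$$

*Proof.* Start the model with no rays at a small positive time. Its mean solves the modified Bessel equation and is at most $I_0(r)$. By Fatou's lemma, $\mathbb EZ\le I_0(r)$ on the whole cone, so $\Psi^a_\delta$ is finite.

The observation time is $r=T\sigma(\delta)/\delta^3=T/\delta^2+T/24+o(1)$. Put $T_\delta=\delta^2r$. Averaging over $y$ and conditioning at time $r_0$ gives

$$\mathbb EZ(r)^\nu=\Big(\frac{\delta e^{r-r_0}}{a\sqrt{T_0T_\delta}}\Big)^\nu\,\mathbb E\Big[m^\nu\,\mathbb E\Big(\int z^\delta(T_\delta,y)^\nu dy\,\Big|\,\mathcal F_{r_0}\Big)\Big].$$

The probability measures on $\mathbb T$ form a compact set, so every sequence of configurations has a subsequence to which Proposition 4.1 applies. By (2.5) and Lemma 2.2, the conditional expectation is therefore

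$$(T/T_0)^{\nu(\nu-1)/2a}\big(\mathbb Ez(T,0)^\nu+o(1)\big).$$

The error tends to zero uniformly in the configuration, as $\delta\to0$ and then $T_0\to0$. In particular $\mathbb Em^\nu$ is finite, and it cancels in the ratio. ∎

*Proof of Theorem 1.2.* Exchanging $t$ and $u$ at fixed $\eta$ replaces $(\delta,a,T)$ with $(a\delta,1/a,a^3T)$. Proposition 3.2 thus gives

$$\Psi^a_\delta(\nu,T)=\Psi^{1/a}_{a\delta}(\nu/a,a^3T).$$

We also have $e_a(\nu)=e_{1/a}(\nu/a)$. Apply Proposition 4.2 to both sides and let $\tilde T\to0$, using Proposition 2.1. For $0<\nu\le\min(1,a)$ we get

$$\mathbb E\,e^{\nu\mathcal H_a(T)}=\mathbb E\,e^{(\nu/a)\mathcal H_{1/a}(a^3T)},$$

which proves equality in law. ∎

*Proof of Corollary 1.5.* Since $\mathbb Ez=1$, we have $\mathbb E\,e^{\mathcal H_{1/a}(a^3T)}=e^{a^3T/24}$, and (i) follows. For (ii), combine Theorem 1.2 with the last statement of Proposition 2.1. ∎

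## 5. Fredholm determinants

Throughout this section, $a>1$ and $0<\nu<1$.

### 5.1. Gaussian averages

Suppose $|p_n(\rho)|\le Cu^{n/2}$. With independent standard Gaussians $b_n,b_n'$, set

$$\vartheta(\theta)=\sum_{n>0}\frac{2(-1)^{n-1}p_n(\rho)}{n(1-u^n)}\sin n\theta+\sum_{n>0}\sqrt{\delta w(n\delta)}\,\big(b_n\sin n\theta+b_n'\cos n\theta\big).$$

Write $e^{i\vartheta(\theta)}=\sum_xJ_xe^{ix\theta}$, and define

$$L_s(x,j)=\frac{J_{x+j}}{\sqrt{1+e^{s-\delta x}}}\quad(x\in\mathbb Z,\ j\ge1),\qquad D(s)=\det(1-L_s^*L_s).$$

**Proposition 5.1.** *Under (2.1), $\mathbb E\big[1/(-e^{-s}t^{1-\ell};t)_\infty\big]=\mathbb E\,D(s)$.*

The proof writes a thermal state as a mixture of coherent states [G63]. A similar average is used for unitary matrix integrals in [Mur22].

*Proof.* Let $\gamma^0$ be a specialization whose power sums are independent centered complex Gaussians of variance $nu^n/(1-t^n)$. In the power-sum basis one checks that

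$$\mathbb E\,P_\mu(\gamma^0)Q_\pi(\bar\gamma^0)=u^{|\mu|}\delta_{\mu\pi}.$$

By the branching rule, the sum in (2.1) equals $\mathbb E\,P_\lambda(\gamma)Q_\lambda(\bar\gamma)$, where $\gamma=(\rho,\gamma^0)$.

Tilt the Gaussian law by the Cauchy sum $\exp\sum_n(1-t^n)|p_n(\gamma)|^2/n$. After the tilt, the $p_n(\gamma)$ are independent Gaussians with mean $p_n(\rho)/(1-u^n)$ and variance $nu^n/((1-t^n)(1-u^n))$. The measure (2.1) is then the average of the corresponding Hall–Littlewood probability measures.

Apply (2.3). By [O01], the points $x_j=\lambda_j'-j$ of the Schur measure are determinantal with kernel $\sum_{j\ge1}J_{x+j}\bar J_{x'+j}$. Here $\vartheta=2\operatorname{Im}\sum_n(-1)^{n-1}p_n(\gamma)e^{in\theta}/n$, which has the stated law. ∎

Integrating in $s$, we obtain

$$C_\delta\,\mathbb E\,t^{-\nu\ell}=\mathbb E\int e^{\nu s}(1-D(s))\,ds,\qquad C_\delta=\int e^{\nu s}\Big(1-\frac1{(-te^{-s};t)_\infty}\Big)ds.\tag{5.1}$$

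For $1\le\beta<\min(2,a)$, Parseval's identity gives

$$S_\beta:=\mathbb E_{\rm Schur}\sum_je^{\beta\delta x_j}=\frac\delta{e^{\beta\delta}-1}\int_{|\xi|<\pi/\delta}F_\beta(\delta\xi)\,e^{Y_\beta(\xi)}\frac{d\xi}{2\pi}.$$

Here $F_\beta(\theta)$ is the deterministic factor of $|e^{i\vartheta(\theta-i\beta\delta/2)}|^2$. With $k=n\delta$, the stationary field $Y_\beta$ is

$$Y_\beta(\xi)=\sum_n\sqrt{\delta w(k)}\,\sigma(\beta k)\big(b_n\cos k\xi-b_n'\sin k\xi\big).$$

Jensen's inequality gives $D(s)\ge\exp(-e^{-s}S_1)$. In the other direction, use $D(s)\le\exp(-\operatorname{Tr}L_s^*L_s)$ and $x/(1+x)\ge x-x^\beta$. Thus

$$0\le D(s)-\exp(-e^{-s}S_1)\le\min(1,e^{-\beta s}S_\beta),$$

and integration yields

$$\int e^{\nu s}(1-D(s))\,ds=\frac{\Gamma(1-\nu)}\nu S_1^\nu+O\big(S_\beta^{\nu/\beta}\big).\tag{5.2}$$

Taking $\vartheta=0$ and $\beta>1$ shows that $C_\delta\sim\delta^{-\nu}\Gamma(1-\nu)/\nu$.

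We use two specializations, each with a centering $x_0$.

- **(P)** $p_n(\rho)=(1-u)T\delta_{n,1}/(2\delta^3)$ and $x_0=T/\delta^2$. Then $\log F_\beta(\theta)=T\delta^{-3}\sigma(\beta\delta)\cos\theta$.
- **(J)** $\delta=aT$, $p_n(\rho)=u^{n/2}/\sigma(n\delta)$ and $x_0=\log F_1(0)$. Jacobi's triple product and Poisson summation give

$$F_1(\theta)=\frac{\sqrt{2\pi/a\delta}}{(u;u)_\infty}\sum_{j\in\mathbb Z}e^{-(\theta+2\pi j)^2/2a\delta}.\tag{5.3}$$

Divide (5.1) by $e^{\nu x_0}\,\mathbb Ee^{\nu Y_1(0)}$. We call the result $\Phi_\delta(T)$ in case (P) and $\Phi_*(T)$ in case (J).

For bounded $T$ and $\delta$, both cases satisfy

$$e^{-\beta x_0}F_\beta(\delta\xi)\le Ce^{-cT\xi^2},\qquad|\xi|\le\pi/\delta.\tag{5.4}$$

In case (J) this follows from (5.3), because

$$|\log F_\beta-\beta\log F_1|\le2\delta\sum_n\frac{|\sigma(\beta k)-\beta\sigma(k)|}{k\,\sigma(k)\,\sigma(ak)}=O(1).$$

### 5.2. Limit of the kernel

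**Lemma 5.2.** *As $\delta\to0$, we have $\Phi_\delta(T)\to\Phi(T):=\int e^{\nu s}\,\mathbb E[1-\det(1-K_s)]\,ds\in(0,\infty)$.*

*Proof.* Shift $s$ by $x_*=x_0+Y_1(0)$ and tilt the law by $e^{\nu Y_1(0)}$. Then $b_n$ acquires the mean $\nu\sqrt{\delta w(k)}\,\sigma(k)$, and

$$\Phi_\delta(T)=\int e^{\nu s}\,\mathbb E[1-D(s+x_*)]\,ds.$$

Put $\Theta_\delta(\xi)=\vartheta(\delta\xi)-\vartheta(0)-x_*\xi$. Realize the centered Gaussians as normalized increments of $B_1,B_2$. Then $\Theta_\delta(\xi)\to\Theta(\xi)$ in $L^2$ for $|\operatorname{Im}\xi|\le\frac12$. Indeed, the integrands defining $\Theta$ are bounded near $k=0$ and decay exponentially.

Let $\phi_\delta(\xi)=e^{i\Theta_\delta(\xi-i/2)}\mathbf 1_{|\xi|<\pi/\delta}$. Then $|\phi_\delta|^2=e^{-x_0}F_1(\delta\xi)e^{Y_1(\xi)-Y_1(0)}$ on its support. The last exponent has mean $-\nu R_\delta(\xi)$ and variance $2R_\delta(\xi)$, where

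$$R_\delta(\xi)=\delta\sum_nw(k)\sigma(k)^2(1-\cos k\xi)\le C|\xi|.$$

By (5.4), $\mathbb E|\phi_\delta(\xi)|^4\le Ce^{-c\xi^2}$. Hence $\phi_\delta\to e^{i\Theta(\cdot-i/2)}$ in $L^2(\Omega\times\mathbb R)$.

For $v=\delta x-x_*$, a shift of contour gives

$$\delta^{-1}e^{-i\vartheta(0)}J_x=e^{-v/2}\int\phi_\delta(\xi)e^{-iv\xi}\,\frac{d\xi}{2\pi}.$$

Regard $e^{-i\vartheta(0)}L_{s+x_*}$ as an integral operator with a step-function kernel. By Parseval's identity, it depends linearly on $\phi_\delta$, with Hilbert–Schmidt norm at most $e^{-s/2}\|\phi_\delta\|_{L^2}$.

For a fixed smooth compactly supported function in place of $\phi_\delta$, these kernels converge in Hilbert–Schmidt norm, uniformly in the lattice offset. By density, our operator converges in probability to the one with kernel $A(v+x)/\sqrt{1+e^{s-v}}$. So $D(s+x_*)\to\det(1-K_s)$ in probability.

The bound $\mathbb E[1-D(s+x_*)]\le\min(1,Ce^{-s})$ allows dominated convergence. Positivity holds because $A\ne0$. ∎

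By Proposition 3.1, $\Phi_\delta(T)/\Psi^a_\delta(\nu,T)$ does not depend on $T$. Proposition 4.2 and Lemma 5.2 now give

$$\Phi(T)=C(a,\nu)\,T^{e_a(\nu)}\,\mathbb E\,e^{\nu\mathcal H_a(T)}.\tag{5.5}$$

### 5.3. Proof of Theorem 1.3: the constant

We find $C(a,\nu)$ by letting $T\to0$. In this limit, $S_1$ is an integral of the exponential of a logarithmically correlated field. Such integrals, and a duality analogous to Theorem 1.2, were studied by the replica method in [FLR09]. Here we compare case (P) with case (J), which can be summed exactly.

**Lemma 5.3.** *As $T\to0$, we have $\Phi(T)-\Phi_*(T)=o(T^{e_a(\nu)})$.*

*Proof.* We treat case (J) and case (P) with $0<\delta\le aT$ together. Let $Y^{\rm low}$ be the contribution to $Y_1(0)$ of the modes $k\le\sqrt T$. Near $k=0$, we have $w(k)\sigma(\beta k)^2=2\beta^2/(ak)+O(1)$. Therefore

$$\mathbb Ee^{\nu Y^{\rm low}}\le CT^{\nu^2/2a}\,\mathbb Ee^{\nu Y_1(0)}.$$

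Tilt the law by $e^{\nu Y^{\rm low}}$. Then $Y_\beta(\xi)-\beta Y^{\rm low}$ has mean $O(1+\sqrt T|\xi|)$ and variance $(\beta^2/a)\log(1/T)+O(1+\sqrt T|\xi|)$. For any set $I\subset[-\pi/\delta,\pi/\delta]$, Jensen's inequality and (5.4) give

$$\frac{\mathbb E\big(\int_Ie^{-\beta x_0}F_\beta\,e^{Y_\beta}d\xi\big)^{\nu/\beta}}{\mathbb Ee^{\nu Y_1(0)}}\le C\,T^{\frac{\nu^2}{2a}-\frac\nu2\left(\frac\beta a+\frac1\beta\right)}\Big(\int_{\sqrt TI}e^{-cx^2}dx\Big)^{\nu/\beta}.\tag{5.6}$$

The power of $T$ equals $e_a(\nu)$ for $\beta=1$ and is strictly larger for $1<\beta<a$. So the error in (5.2) is negligible.

By subadditivity of $x^\nu$ and (5.6), we may restrict $S_1$ to $|\xi|\le\varrho/\sqrt T$. The resulting error, divided by $T^{e_a(\nu)}$, tends to zero as $\varrho\to\infty$. On this window, $e^{-x_0}F_1(\delta\xi)=(1+o(1))e^{-T\xi^2/2}$ in both cases.

It remains to show that

$$\mathbb E\Big(\int_{|\xi|\le\varrho/\sqrt T}e^{-T\xi^2/2+Y_1(\xi)}d\xi\Big)^\nu\Big/\,\mathbb Ee^{\nu Y_1(0)}\tag{5.7}$$

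is independent of $\delta\in(0,aT]$ up to a factor $1+o(1)$. The covariance of $Y_1$ is $\operatorname{Var}Y_1(0)-R_\delta$. The function $k\mapsto w(k)\sigma(k)^2(1-\cos k\xi)$ has total variation at most $C(1+|\xi|)\log(2+|\xi|)$. For two values of $\delta$, its Riemann sums $R_\delta$ thus differ by at most $\varepsilon=C_\varrho\sqrt T\log(1/T)$ on the doubled window.

Adding an independent Gaussian constant to $Y_1$ does not change (5.7), so we may assume that the two variances agree. Kahane's inequality [Kah85] says that increasing the covariance, with the exponential normalized to mean one, decreases the expectation of a concave function of the integral. Apply it after adding an independent Gaussian constant of variance $\varepsilon$ to either field. The ratio of the two values of (5.7) then lies between $e^{-\varepsilon}$ and $e^{\varepsilon}$. Finally, let $\delta\to0$ in case (P). ∎

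**Lemma 5.4.** *As $T\to0$, we have $\Phi_*(T)\sim c_a(\nu)(2\pi T)^{-\nu/2}(aT)^{\nu(\nu-1)/2a}$.*

*Proof.* In case (J), the function in (2.2) is $F(v)=(-\sqrt u\,v;u)_\infty(-\sqrt u/v;u)_\infty$. The $q$-Morris identity of Habsieger and Kadell (see [FW08]), with its first two parameters sent to infinity, states that for positive integers $l$,

$$\mathrm{CT}\prod_{i=1}^nF(v_i)\prod_{i<j}(v_j/v_i;u)_l\,(uv_i/v_j;u)_l=\prod_{j=1}^n\frac{(u;u)_{jl}}{(u;u)_\infty(u;u)_l}.$$

This evaluates (2.2) at $t^{-1}=u^l$ for every $l$, and hence as a formal series in $t^{-1}$ and $u$. The result is $\mathbb Et^{-n\ell}=\prod_{j=1}^n(ut^{-j};u)_\infty^{-1}$. In other words,

$$\mathbb E\,x^\ell=\frac{(u;t,u)_\infty}{(ux;t,u)_\infty}\tag{5.8}$$

for $x=t^{-n}$. The weight of $\lambda$ is $u^{|\lambda|}$ times a function of $t$, so each coefficient in $u$ is a polynomial in $x$. Thus (5.8) holds formally for all $x$. After multiplication by $\Pi=1/(u;t,u)_\infty$, all coefficients are nonnegative. The identity therefore holds numerically for $0<x<1/u$.

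Take $x=t^{-\nu}$. Use (5.1), (5.3) and $-\log(u;u)_\infty=\frac\delta2\sum_nw(k)(1-e^{-k})$. Since $\delta=aT$, we obtain

$$\Phi_*(T)\sim\frac{\Gamma(1-\nu)}{\nu\,(2\pi T)^{\nu/2}}\exp\Big[\delta\sum_n\frac{w(k)}2\Big(e^{\nu k}-1-\nu(1-e^{-k})-\nu^2\sigma(k)^2\Big)\Big].$$

The summand equals $\nu(1-\nu)/(2ak)+O(1)$ near zero. Subtract $\nu(1-\nu)e^{-k}/(2ak)$, whose contribution is $\frac{\nu(1-\nu)}{2a}\log\frac1\delta+o(1)$. The remainder is a Riemann sum for the integral in $c_a(\nu)$. ∎

*Proof of Theorem 1.3.* As $T\to0$, we have $\mathbb Ee^{\nu\mathcal H_a(T)}\to1$. Lemmas 5.3 and 5.4 therefore identify the constant in (5.5), and this gives the stated formula. ∎

## 6. Moments at several points

The formula of Theorem 1.4 is suggested by letting $\delta\to0$ in (2.2). We verify it directly, following the argument for the line in [BC14].

*Proof of Theorem 1.4.* Let $\Upsilon(T,y)$ be the right side. The function $f$ is holomorphic for $1<\operatorname{Re}\zeta<a-1$ and has three further properties.

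- The function $(\zeta-1)f(\zeta)$ is odd and holomorphic for $|\operatorname{Re}\zeta|<a-1$.
- We have $f(a-\zeta)=f(\zeta)$.
- By Stirling's formula, $f(\zeta)\sim|\operatorname{Im}\zeta/a|^{-2/a}$ on vertical lines.

At $y_i=y_{i+1}$, the operator $\partial_{i+1}-\partial_i+aT$ multiplies the integrand by $-aT(\zeta_i-\zeta_{i+1}-1)$. The two contours can then be moved together, and the integral vanishes by antisymmetry.

The second property and the substitution $(\zeta_2,\dots,\zeta_n,\zeta_1-a)$ give $\Upsilon(T,y_2,\dots,y_n,y_1+1)=\Upsilon(T,y)$. So $\Upsilon$ extends to a continuous symmetric function on $\mathbb T^n$. Differentiating under the integral and using the boundary conditions, we find that it is a distributional solution of

$$\partial_T\Upsilon=\frac1{2a^2T^2}\sum_i\partial_i^2\Upsilon+\frac1{aT}\sum_{i<j}\big(\delta_0(y_i-y_j)-1\big)\Upsilon.\tag{6.1}$$

Substitute $\zeta_j=-ja/n+ix_j/\sqrt T$. Since $a>n$, Mehta's integral [FW08] converges:

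$$\int_{\mathbb R^n}\prod_{i<j}|x_i-x_j|^{-2/a}\prod_j\frac{e^{-x_j^2/2}\,dx_j}{\sqrt{2\pi}}=\prod_{j=1}^n\frac{\Gamma(1-j/a)}{\Gamma(1-1/a)}.$$

By the third property and dominated convergence, $\Upsilon(T,\cdot)\to1$ uniformly as $T\to0$.

The function $\mathbb E\prod_jz^{T_0}(T,y_j)$ solves (6.1) with value $1$ at $T_0$ [BC95]. After the scalar part of the potential is factored out, Duhamel's series for (6.1) has positive kernels. Bounded solutions are therefore unique and depend monotonically on their initial data. Hence

$$\Upsilon(T,y)=(1+o(1))\,\mathbb E\prod_jz^{T_0}(T,y_j)\qquad(T_0\to0).$$

Now apply (2.7). ∎

**Remark 2.3** (dependence on $a$; a complement to Subsect. 2.2). At fixed $a^2T$, the $k$-th chaos term in the proof of Proposition 2.1 is $a^{-k/2}$ times a variable whose law, jointly in $k$, does not depend on $a$. Hence the law of $z$ is continuous in $a$, and its integer moments are entire functions of $1/a$. Theorem 1.4 thus determines these moments for every $a>0$.
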